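\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The exact regularity threshold for invariant structures near Couette flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study 2D Euler flows in a periodic channel whose vorticity is close to that of the Couette flow $(y,0)$. Lin and Zeng found non-parallel steady flows in every $H^s$ neighborhood with $s<\frac32$, and excluded non-parallel travelling waves for $s>\frac32$. We settle the critical case and remove the restriction to travelling waves, in all the spaces $W^{s,p}$, $1\le p\le\infty$. First, non-parallel steady flows of any minimal period exist in every $W^{1+1/p,p}$ neighborhood, in particular in $H^{3/2}$ and in $C^1$. Second, if $s>1+\frac1p$, any solution that stays in a small $W^{s,p}$ neighborhood for all $t\ge0$ is a steady shear flow. Such a neighborhood therefore contains no time-periodic, quasi-periodic or other invariant structure except shear flows. In $H^s$ we also bound the exit time by the time scale of the linearized equation.
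\end{abstract}

\section{Introduction}

Let $\T=\R/T\mathbf{Z}$ and $\Omega=\T\times(-1,1)$. An ideal fluid in $\Omega$ obeys the Euler equation
\begin{equation}\label{euler}
\begin{cases}
u_t+uu_x+vu_y=-P_x,\qquad v_t+uv_x+vv_y=-P_y,\\
u_x+v_y=0,\qquad v=0\ \text{ on }\{y=\pm1\}.
\end{cases}
\end{equation}
The vorticity $\omega=u_y-v_x$ satisfies
\begin{equation}\label{vort}
\omega_t+u\omega_x+v\omega_y=0,\qquad -\Delta v=\omega_x .
\end{equation}
By a solution we mean the unique global solution with bounded initial vorticity. Shear flows $(U(y),0)$ are steady, and the Couette flow $(y,0)$ has $\omega=1$.

For the equation linearized at Couette flow, $v$ decays in time. Bedrossian and Masmoudi \cite{BM} proved this inviscid damping at the nonlinear level for Gevrey perturbations on $\T\times\R$. Ionescu and Jia \cite{IJ} did so in the channel, for perturbations supported away from the walls. Deng and Masmoudi \cite{DM} found an instability in weaker Gevrey classes.

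In Sobolev spaces, a first question is whether a small neighborhood of Couette flow contains invariant structures other than shear flows. Lin and Zeng \cite{LZ} constructed non-parallel steady flows with $\omega-1$ arbitrarily small in $H^s$ for $s<\frac32$. They also showed that for $s>\frac32$ all nearby travelling waves are shear flows. Further examples were given in \cite{CL,FMM}. Recently Guo, Luo and Qin \cite{GLQ} considered the infinite channel. They constructed travelling waves that are small in $W^{s,p}$ for $s<1+\frac1p$, and excluded them for $s>1+\frac1p$, $1<p\le\infty$. These results leave two questions open: what happens at the critical index, and whether invariant structures with a general time dependence exist above it. The second was raised in \cite{LZ}. We answer both.

Below, $W^{s,p}$ is the Sobolev--Slobodeckij space on $\Omega$. For $p=\infty$ and non-integer $s$ it is the H\"older space. The first result puts the critical index on the side of existence.

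\begin{theorem}\label{thm-ex}
For any $T>0$ there are smooth steady solutions $(u_n,v_n)$ of (\ref{euler}), with minimal $x$-period $T$ and $v_n\not\equiv0$, such that
\[
\|\omega_n-1\|_{W^{1+1/p,\,p}(\Omega)}\to0\qquad\text{for every }1\le p\le\infty .
\]
\end{theorem}

Thus nonlinear inviscid damping fails in every (vorticity) $H^{3/2}$, $C^1$ or $W^{2,1}$ neighborhood of Couette flow. Our main result is that above the critical index only shear flows can stay near Couette flow, even for positive times alone.

\begin{theorem}\label{thm-rig}
Let $T>0$, $1\le p\le\infty$ and $s>1+\frac1p$. There is $\eps_0>0$ such that any solution of (\ref{euler}) with
\[
\sup_{t\ge0}\|\omega(t)-1\|_{W^{s,p}(\Omega)}\le\eps_0
\]
is a steady shear flow.
\end{theorem}

The symmetry $(t,x,v)\mapsto(-t,-x,-v)$ gives the same statement for $t\le0$. No form of time dependence is assumed. So the ball contains no non-shear periodic, quasi-periodic or recurrent orbit, and no non-shear solution converges in $W^{s,p}$ to a point of its interior. The two theorems together give a complete classification.

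\begin{corollary}
Let $1\le p\le\infty$ and $s\ge0$. Every (vorticity) $W^{s,p}$ neighborhood of Couette flow contains the forward orbit of a non-shear solution if and only if $s\le1+\frac1p$.
\end{corollary}

In $H^s$ we can say how soon a solution leaves. Write $\bar f(y)$ for the $x$-average of $f$, and $f_{\ne}=f-\bar f$.

\begin{theorem}\label{thm-time}
Let $T>0$ and $s>\frac32$. There are $\eps_0,C>0$ such that, if a solution satisfies $\|\omega(t)-1\|_{H^s}\le\eps\le\eps_0$ for $0\le t\le t_1$, then
\[
t_1^{\,s}\,\|\omega_{\ne}(0)\|_{L^2}\le C\eps .
\]
\end{theorem}

The power $t^s$ is the growth rate in $H^s$ of the solutions $\omega^0(x-ty,y)$ of the linearized equation. Since $\|\omega-1\|_{L^2}$ is conserved, we also obtain norm inflation for \emph{every} small non-shear perturbation.

\begin{corollary}\label{cor-infl}
Let $s>\frac32$ and $0\le\vartheta<\frac{2s}3-1$. There is $c=c(T,s,\vartheta)>0$ such that every non-shear solution satisfies
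\[
\limsup_{t\to\infty}\|\omega(t)-1\|_{H^s}\ge c\,\|\omega(0)-1\|_{L^2}^{-\vartheta}.
\]
\end{corollary}

Unbounded growth of strong norms is known for special or generic data; see \cite{Na,DEJ,AS}. Corollary \ref{cor-infl} gives only a finite amount of growth, but it has no exceptional data. We stress that our results do not decide whether $v(t)\to0$ when $\omega-1$ is small in $H^s$, $s>\frac32$, only at $t=0$.

For the Vlasov--Poisson system, general invariant structures were excluded above $H^{3/2}$ in \cite{LZ2}. For the Euler equation there is an additional difficulty: the term $(u-y)\omega_x$ has the same order as $y\omega_x$. We handle it in two ways. For $p\le2$ we show that a bounded quadratic functional is monotone along the nonlinear flow. For $p\ge2$ we follow fluid particles for almost the whole nonlinear time scale, by means of an adiabatic invariant.

Theorem \ref{thm-ex} is proved in Section 2. Section 3 contains the proofs of Theorem \ref{thm-rig} for $p\le2$, Theorem \ref{thm-time} and Corollary \ref{cor-infl}. Section 4 treats $p\ge2$. The three sections are independent. Constants $C$, and those implicit in $O(\cdot)$, depend only on $T$ and the regularity exponents.

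In Sections 3 and 4 we use a Galilean transformation to make the conserved quantity $\int_\Omega u$ zero. The velocity is then determined by
\[
\bar u_y=\bar\omega,\qquad (u_{\ne},v)=(\psi_y,-\psi_x),\qquad \Delta\psi=\omega_{\ne},\quad \psi|_{y=\pm1}=0 .
\]
By uniqueness, a solution with $\omega_{\ne}=0$ at one time is a steady shear flow.

\section{Existence of steady flows in $W^{1+1/p,\,p}$}

As in \cite{LL,LZ}, we bifurcate from a shear flow $U$ for which $U''/U$ is close to a negative point mass. In \cite{LZ} this mass comes from a single scale. Here it is spread over many scales, which gains a logarithm in the critical norms. For $0<\gamma<\frac14$ and $0\le a<\frac14$, set
\[
\Lambda(y)=\sqrt{y^2+\gamma^2},\qquad N=\log\frac1\gamma,\qquad U_a(y)=y-a\int_0^y\Lambda .
\]

\begin{lemma}\label{lem-norm}
For each $1\le p\le\infty$, $\|\Lambda\|_{W^{1+1/p,p}(\Omega)}=o(N)$ as $\gamma\to0$.
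\end{lemma}

\begin{proof}
On $\R$, the function $\Lambda'$ increases from $-1$ to $1$, and $\Lambda''\le1/\gamma$. So $\Lambda$ is bounded in $W^{1,\infty}(\Omega)$ and in $W^{2,1}(\Omega)$. Let $1<p<\infty$. For $h>0$, the positive function $\Lambda'(\cdot+h)-\Lambda'$ has integral $2h$ and is at most $\min(2,h/\gamma)$. Integrating out the horizontal variables in the Gagliardo seminorm, we get
\[
[\Lambda']_{W^{1/p,p}}^p\le C\int_0^2\|\Lambda'(\cdot+h)-\Lambda'\|_{L^p(\R)}^p\frac{dh}{h^2}
\le C\int_0^2\min\Big(2,\frac h\gamma\Big)^{p-1}\frac{dh}h\le CN .
\]
Hence the norm is $O(N^{1/p})$.
\end{proof}

Let $k_0=2\pi/T$, and let $\mathcal L_a=-\frac{d^2}{dy^2}+Q_a$ with Dirichlet conditions at $y=\pm1$, where
\[
Q_a=\frac{U_a''}{U_a}=-\frac{a}{\Lambda(y)\big(1-a\int_0^1\Lambda(\tau y)\,d\tau\big)} .
\]
The potential is smooth, $Q_a\le-a/\Lambda$, and $\partial_aQ_a<0$.

\begin{lemma}\label{lem-eig}
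For small $\gamma$ there is $a_\gamma\in(0,C/N)$ such that the lowest eigenvalue of $\mathcal L_{a_\gamma}$ is $-k_0^2$. Moreover, $0$ is not an eigenvalue of $\mathcal L_{a_\gamma}$.
\end{lemma}

\begin{proof}
The lowest eigenvalue $e(a)$ is continuous, and $e(0)=\pi^2/4$. We have
\[
\int_{-1}^1\frac{(1-|y|)^2}{\Lambda}\,dy\ge\frac14\int_\gamma^{1/2}\frac{dy}y\ge\frac N8 .
\]
So the test function $1-|y|$ gives $e(a)\le\frac32(2-aN/8)$. This is less than $-k_0^2$ at $a=8(2+k_0^2)/N$, and $a_\gamma$ exists by continuity.

An eigenfunction with eigenvalue $0$ would not be the ground state, so it would have at least three zeros in $[-1,1]$. The function $U_{a_\gamma}$ solves the same differential equation and does not vanish at $\pm1$. By Sturm's separation theorem it would have two zeros. This is impossible, since it is strictly increasing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ex}]
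Fix a small $\gamma$. The stream function $\psi_a=\int_0^yU_a$ equals $G_a(y^2)$, where
\[
G_a(0)=0,\qquad G_a'(r)=\frac12\Big(1-a\int_0^1\sqrt{\tau^2r+\gamma^2}\,d\tau\Big)>0\quad(-\gamma^2<r<2).
\]
Define $f_a(\psi)=1-a\big(G_a^{-1}(\psi)+\gamma^2\big)^{1/2}$. It is smooth in $(a,\psi)$ near $\{a_\gamma\}\times\psi_{a_\gamma}([-1,1])$. It satisfies $f_a(\psi_a)=\psi_a''$, and hence $f_a'(\psi_a)=Q_a$. Consider
\[
\mathcal F(a,\phi)=-\Delta\phi+f_a(\psi_a+\phi)-f_a(\psi_a),
\]
for small $\phi\in C^{4,1/2}(\bar\Omega)$ that are even in $x$ and vanish at $y=\pm1$. This is a smooth map into the even functions of $C^{2,1/2}(\bar\Omega)$, and $\mathcal F(a,0)=0$.

The operator $\mathcal F_\phi(a_\gamma,0)=-\partial_x^2+\mathcal L_{a_\gamma}$ is symmetric and Fredholm of index zero. Expand in $\cos jk_0x$, $j\ge0$. By Lemma \ref{lem-eig}, the kernel is spanned by $\phi_*=\phi_0(y)\cos k_0x$, where $\phi_0$ is the ground state of $\mathcal L_{a_\gamma}$. The range consists of the functions orthogonal to $\phi_*$. It does not contain $\mathcal F_{a\phi}(a_\gamma,0)\phi_*$, because $\int_\Omega\partial_aQ_a\,\phi_*^2<0$. These are the hypotheses of the Crandall--Rabinowitz theorem \cite{CR}. It provides zeros $(a(\tau),\phi(\tau))$ of $\mathcal F$ with
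\[
a(\tau)\to a_\gamma,\qquad \phi(\tau)=\tau\phi_*+o(\tau)\ \text{ in }C^{4,1/2},\qquad\text{as }\tau\to0 .
\]

The function $\psi=\psi_{a(\tau)}+\phi(\tau)$ solves $\Delta\psi=f_{a(\tau)}(\psi)$ and is constant on the walls. It is smooth by elliptic regularity, and $(\psi_y,-\psi_x)$ is a steady solution. For small $\tau\ne0$, the $\cos k_0x$ coefficient of $\psi$ is not zero. So $v\not\equiv0$ and the minimal period is $T$. As $\tau\to0$, the vorticity tends to $1-a_\gamma\Lambda$ in $C^2$. Choose $\tau\neq0$ so that this distance is less than $\gamma$. By Lemmas \ref{lem-norm} and \ref{lem-eig}, for every $p$,
\[
\|\omega-1\|_{W^{1+1/p,p}}\le C\gamma+\frac CN\|\Lambda\|_{W^{1+1/p,p}}\to0\qquad\text{as }\gamma\to0 .\qedhere
\]
\end{proof}

\section{Non-existence of invariant structures in $W^{s,p}$ $(p\le2)$}

Throughout this section we fix
\begin{equation}\label{expo}
1<p\le2,\qquad \tfrac12<\sigma<\tfrac32-\tfrac1p,\qquad 2\sigma<r\le2,
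\end{equation}
and consider a solution with
\begin{equation}\label{H1}
\|\omega(t)-1\|_{H^r}+\|\omega_y(t)\|_{L^p_xH^\sigma_y}\le\eps\qquad(0\le t\le t_1).
\end{equation}

\begin{proposition}\label{prop1}
If $\eps$ is small enough, independently of $t_1$, then for each $j\ge\sigma$ there is $c=c(T,p,\sigma,r,j)>0$ such that
\[
\sup_{0\le t\le t_1}\|\omega_{\ne}(t)\|_{H^j}\ge c\,t_1^{\,j}\,\|\omega_{\ne}(0)\|_{L^2}.
\]
\end{proposition}

Let $E$ be an extension operator in the variable $y$, bounded from $H^j(\Omega)$ to $H^j(\T\times\R)$ for $0\le j\le3$. On $\T\times\R$ define
\[
w=\mathbf 1_\Omega\,\omega_{\ne},\qquad F=\mathbf 1_\Omega\,v\omega_y,\qquad b=E(u-y).
\]
Elliptic regularity gives $\|b\|_{H^{r+1}}\le C\eps$. By (\ref{vort}),
\begin{equation}\label{weq}
w_t+yw_x=-(bw_x+F)_{\ne},
\end{equation}
and every term is in $L^\infty_tL^2$. We denote the Fourier variable by $\xi=(k,\eta)\in\frac{2\pi}T\mathbf Z\times\R$, and $\int d\xi$ includes the sum over $k$. Note that $\hat w=0$ for $k=0$. With $\langle\tau\rangle=(1+\tau^2)^{1/2}$, let
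\[
A(\rho)=\int_0^\rho\langle\tau\rangle^{-2\sigma}d\tau .
\]
This function is bounded. For $L\ge1$ define
\[
M_L=\int A\Big(\frac\eta{Lk}\Big)|\hat w|^2d\xi,\qquad
D_L=\frac1L\int\Big\langle\frac\eta{Lk}\Big\rangle^{-2\sigma}|\hat w|^2d\xi .
\]
Bounded monotone weights of this kind were used for the linearized equation by Zillinger \cite{Zi}; see also the conjugate operator method of \cite{GNRS}. Different Lyapunov functionals, based on the escape of vorticity in unbounded domains, appear in \cite{GL}. The point here is that the nonlinear terms are controlled by the weak quantities $D_L$. We need two lemmas.

\begin{lemma}\label{lem-sym}
For $k,k'\ne0$, $\rho=\eta/(Lk)$ and $\rho'=\eta'/(Lk')$,
\[
|k'A(\rho)-kA(\rho')|\le C|k-k'|+\frac CL\langle\eta-\eta'\rangle^{2\sigma}\langle\rho\rangle^{-\sigma}\langle\rho'\rangle^{-\sigma}.
\]
\end{lemma}

\begin{proof}
If $|k-k'|\ge|k|/2$, the first term on the right suffices, since $A$ is bounded. Otherwise $\frac12\le k'/k\le\frac32$. Put $\rho''=\eta'/(Lk)$ and write
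\[
k'A(\rho)-kA(\rho')=(k'-k)A(\rho)+k\big(A(\rho'')-A(\rho')\big)+k\big(A(\rho)-A(\rho'')\big).
\]
Since $|\tau A'(\tau)|\le1$, we have $|A(\rho'')-A(\rho')|\le|\log(k'/k)|$. So the first two terms are $O(|k-k'|)$. For the third we use
\[
|A(\rho)-A(\rho'')|\le C|\rho-\rho''|\,\langle\rho-\rho''\rangle^{2\sigma-1}\langle\rho\rangle^{-\sigma}\langle\rho''\rangle^{-\sigma}.
\]
This follows from the mean value theorem if $|\rho-\rho''|\le\frac12\max(\langle\rho\rangle,\langle\rho''\rangle)$. In the opposite case its right side is bounded from below. It remains to note that $|k||\rho-\rho''|=|\eta-\eta'|/L$, that $\langle\rho-\rho''\rangle\le C\langle\eta-\eta'\rangle$, and that $\langle\rho''\rangle$ is comparable to $\langle\rho'\rangle$.
\end{proof}

\begin{lemma}\label{lem-cubic}
Under (\ref{H1}),
\[
\int|\hat F||\hat w|\,d\xi+\iint|\widehat{b_x}(\xi-\xi')|\,|\hat w(\xi)|\,|\hat w(\xi')|\,d\xi\,d\xi'\le C\eps D_1 .
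\]
\end{lemma}

\begin{proof}
Step 1: The velocity. Extend $v$ by zero. By (\ref{vort}),
\[
\|\nabla v\|_{L^2}^2=\int vw_x\le\|\nabla v\|_{L^2}\|\langle\eta/k\rangle^{-1}\hat w\|_{L^2}.
\]
Since $\sigma<1$ and $b_x=-Ev_y$, this gives
\begin{equation}\label{vD}
\|v\|_{H^1}+\|b_x\|_{L^2}\le CD_1^{1/2}.
\end{equation}

Step 2: The first integral. We have $\langle\eta/k\rangle^\sigma\le1+|k|^{-\sigma}|\eta|^\sigma$ and $\sum_{k\ne0}|k|^{-2\sigma}<\infty$. Therefore
\[
\int|\hat F||\hat w|\,d\xi\le CD_1^{1/2}\big(\|F\|_{L^2}+\|F\|_{L^1_xH^\sigma_y(\R)}\big).
\]
As $r>1$, the H\"older and Sobolev inequalities give $\|F\|_{L^2}\le C\eps\|v\|_{H^1}$. As $\frac12<\sigma<1$, the space $H^\sigma(-1,1)$ is an algebra, and extension by zero is bounded on its subspace of functions vanishing at $\pm1$. For almost every $x$, the function $v\omega_y$ lies in this subspace. With $p'=p/(p-1)$ we obtain
\[
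\|F\|_{L^1_xH^\sigma_y(\R)}\le C\|v\|_{L^{p'}_xH^\sigma_y}\|\omega_y\|_{L^p_xH^\sigma_y}\le C\eps\|v\|_{H^1}.
\]
Here we used $H^1\subset H_x^{1-\sigma}H_y^\sigma\subset L_x^{p'}H_y^\sigma$, which holds because $1-\sigma>\frac1p-\frac12$. Now apply (\ref{vD}).

Step 3: The second integral. By Young's inequality it is at most $C\|b_x\|_{L^2}\|\hat w\|_{L^{4/3}}^2$. Let $w_k(y)$ be the Fourier coefficients of $w$ in $x$. Since $(|k|\langle\eta\rangle)^{-\sigma/2}$ is in $L^4(\{k\ne0\})$,
\[
\|\hat w\|_{L^{4/3}}^2\le C\sum_{k\ne0}|k|^\sigma\|w_k\|_{H^{\sigma/2}(\R)}^2 .
\]
Set
\[
d_k=\|\langle\eta/k\rangle^{-\sigma}\hat w(k,\cdot)\|_{L^2_\eta},\qquad
n_k(j)=\big\||\xi|^j\widehat{E\omega_{\ne}}(k,\cdot)\big\|_{L^2_\eta}.
\]
The pairing of $w_k$ with $(E\omega_{\ne})_k$ equals $\|w_k\|_{L^2}^2$. Hence $n_k(0)^2\le Cd_k|k|^{-\sigma}n_k(\sigma)$. Multiplying this by $n_k(\sigma)^2\le n_k(0)n_k(2\sigma)$, we find
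\[
n_k(0)\,n_k(\sigma)\le Cd_k|k|^{-\sigma}n_k(2\sigma).
\]
Multiplication by $\mathbf 1_{(-1,1)}$ is bounded on $H^{\sigma/2}(\R)$, because $\sigma/2<\frac12$. So
\[
\|w_k\|_{H^{\sigma/2}}^2\le Cn_k(\sigma/2)^2\le Cn_k(0)n_k(\sigma).
\]
Summing in $k$,
\[
\|\hat w\|_{L^{4/3}}^2\le C\sum_{k\neq0} d_k\,n_k(2\sigma)\le CD_1^{1/2}\|\omega_{\ne}\|_{H^{2\sigma}}\le C\eps D_1^{1/2}.
\]
Together with (\ref{vD}), this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop1}]
We differentiate $M_L$ using (\ref{weq}). The Fourier transform of $-yw_x$ is $k\partial_\eta\hat w$. After an integration by parts in $\eta$, this term contributes exactly $-D_L$. By Lemma \ref{lem-cubic}, the term $F$ contributes $O(\eps D_1)$. Since $b$ is real, the contribution of $bw_x$ is a constant multiple of
\[
\iint\big(k'A(\rho)-kA(\rho')\big)\,\hat b(\xi-\xi')\,\hat w(\xi')\,\overline{\hat w(\xi)}\,d\xi\,d\xi' .
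\]
By Lemmas \ref{lem-sym} and \ref{lem-cubic}, this is bounded by $C\eps D_1+C\|\langle\eta\rangle^{2\sigma}\hat b\|_{L^1}D_L$. As $r>2\sigma$, we have $\|\langle\eta\rangle^{2\sigma}\hat b\|_{L^1}\le C\|b\|_{H^{r+1}}\le C\eps$. Thus, uniformly in $L\ge1$,
\begin{equation}\label{mono}
\Big|\frac{d}{dt}M_L+D_L\Big|\le C\eps(D_1+D_L).
\end{equation}
Lemma \ref{lem-cubic} also gives
\begin{equation}\label{ens}
\Big|\frac d{dt}\|w\|_{L^2}^2\Big|=\Big|\int b_xw^2-2\int Fw\Big|\le C\eps D_1 .
\end{equation}

Let $\delta=\|w(0)\|_{L^2}$, which we may assume positive, and let $\delta_*=\sup_{[0,t_1]}\|w\|_{L^2}$. We have $|M_L|\le C\delta_*^2$. For small $\eps$, (\ref{mono}) with $L=1$ gives $\int_0^{t_1}D_1\le C\delta_*^2$. Then (\ref{ens}) gives $|\|w(t)\|_{L^2}^2-\delta^2|\le C\eps\delta_*^2$. Using (\ref{mono}) once more, we conclude that
\[
\frac\delta2\le\|w(t)\|_{L^2}\le2\delta,\qquad\int_0^{t_1}D_L\,dt\le C\delta^2\quad(L\ge1).
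\]

Let $c_0>0$ be a small constant. If $c_0t_1<1$, the proposition follows by taking $t=0$. Otherwise let $L=c_0t_1$. There is a time $t\le t_1$ with $LD_L(t)\le Cc_0\delta^2$. At that time,
\begin{align*}
\frac{\delta^2}4\le\int w\,E\omega_{\ne}
&\le C(LD_L)^{1/2}\big(\|\omega_{\ne}\|_{L^2}+L^{-\sigma}\|\omega_{\ne}\|_{H^\sigma}\big)\\
&\le Cc_0^{1/2}\delta\big(\delta+L^{-\sigma}\|\omega_{\ne}\|_{H^\sigma}\big).
\end{align*}
For small $c_0$ this forces $\|\omega_{\ne}(t)\|_{H^\sigma}\ge L^\sigma\delta$. The case $j>\sigma$ follows from $\|\omega_{\ne}\|_{H^\sigma}\le C\delta^{1-\sigma/j}\|\omega_{\ne}\|_{H^j}^{\sigma/j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rig} for $p\le2$, and of Theorem \ref{thm-time}]
Let $1<p\le2$ and $s>1+\frac1p$. Sobolev embedding in two variables and in one variable gives
\begin{align*}
&W^{s,p}\subset H^r&&\text{if } r<s+1-\tfrac2p,\\
&W^{s,p}\subset L^p_xW_y^{s,p}\subset L^p_xH_y^{1+\sigma}&&\text{if }\sigma<s-\tfrac1p-\tfrac12 .
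\end{align*}
The two upper bounds exceed $1$ and $\frac12$ respectively, so they are compatible with (\ref{expo}). Hence Proposition \ref{prop1} applies when $\eps_0$ is small. Taking $j=1$ and $t_1\to\infty$, we get $\omega_{\ne}(0)=0$. Taking $p=2$ and $j=s$, we get Theorem \ref{thm-time}. Finally, if $s>2$ then $W^{s,1}\subset W^{2,p}$ for some $p\in(1,2]$, which settles the case $p=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-infl}]
Let $s'=s/(1+\vartheta)>\frac32$. By Theorem \ref{thm-rig} in $H^{s'}$, there are arbitrarily large $t$ with
\[
\eps_0^{1+\vartheta}\le\|\omega(t)-1\|_{H^{s'}}^{1+\vartheta}\le C\|\omega(0)-1\|_{L^2}^{\vartheta}\|\omega(t)-1\|_{H^s}.\qedhere
\]
\end{proof}

\section{Non-existence of invariant structures in $W^{s,p}$ $(p\ge2)$}

When $p>2$, the vorticity may have fewer than $\frac32$ derivatives, and Step 2 of Lemma \ref{lem-cubic} is not available. We prove the following instead.

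\begin{proposition}\label{prop2}
Let $0<\alpha\le\frac14$. If $\eps$ is small enough, any solution with
\begin{equation}\label{H2}
\|\omega(t)-1\|_{C^\alpha(\bar\Omega)}+\|\omega(t)-1\|_{L^2_xC^{1,\alpha}_y}\le\eps\qquad\text{for all }t\ge0
\end{equation}
is a steady shear flow.
\end{proposition}

Assume (\ref{H2}) with $\eps$ small, and set
\[
\kappa=\frac{\alpha^2}4,\qquad\beta=\frac{\alpha\kappa}4,\qquad
\mu=\sup_{t\ge0}\|\omega_{\ne}(t)\|_{C^\beta(\bar\Omega)}\le C\eps .
\]
Suppose that $\mu>0$. We shall prove
\begin{equation}\label{goal}
\|\omega_{\ne}(0)\|_{C^\beta}\le\mu/2 .
\end{equation}
The proof uses $\mu$ only as an upper bound. So it applies with any $t_0\ge0$ as the initial time, and this contradicts the definition of $\mu$.

We work with the scales
\[
m=\mu^{1-\beta},\qquad\nu=\mu^{1-2\kappa},\qquad L=\mu^{-1+4\kappa},\qquad\ell=\log\frac1\mu,
\]
so that $\mu<m<\nu<1/L$. Let $U(y)=\bar u(0,y)$. By (\ref{H2}) and Schauder estimates,
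\begin{equation}\label{basic}
\|U'-1\|_{C^{1,\alpha}}+\|u_y-1\|_{L^\infty}\le C\eps,\qquad\|u_{\ne}\|_{C^1}+\|v\|_{C^1}\le C\mu .
\end{equation}
For a reference height $z\in[-1,1]$, put
\[
c_z=U(z)+i\nu,\qquad\theta_z(y)=\frac1{U(y)-c_z}.
\]
The first lemma is a limiting absorption estimate for the Rayleigh operator.

\begin{lemma}\label{lem-res}
Let $\tau\in\{\alpha,\beta\}$ and $q=1/\tau$.

(i) The map $z\mapsto\theta_zf$ has norm at most $C\|f\|_{L^q_xC^\tau_y}$ in $C^\tau([-1,1];W^{-1,q}(\Omega))$.

(ii) The operator $-\Delta+U''\theta_z:W_0^{1,q}\to W^{-1,q}$ has an inverse $\mathcal R_z$. In operator norm, $z\mapsto\mathcal R_z$ has $C^\tau$ norm at most $C$.

(iii) $\|\theta_zf\|_{W^{-1,q}}+\nu\|\theta_zf_y\|_{W^{-1,q}}\le C\ell\|f\|_{L^\infty}$.
\end{lemma}

\begin{proof}
We use the Plemelj--Privalov theorem \cite{Mu}: if $h\in C^\tau(\R)$ is supported in a fixed bounded interval, then $c\mapsto\int h(r)(r-c)^{-1}dr$ has norm at most $C\|h\|_{C^\tau}$ in $C^\tau(\{\operatorname{Im}c>0\})$.

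Let $\varphi$ be a test function on $\Omega$, and $q'=q/(q-1)$. For each $x$,
\begin{equation}\label{morrey}
\|\varphi(x,\cdot)\|_{C^\tau}\le C\|\varphi_y(x,\cdot)\|_{L^{q'}}.
\end{equation}
In $\int\theta_zf\varphi\,dy$ substitute $r=U(y)$, and apply the theorem to $h=(f\varphi/U')\circ U^{-1}$, extended by zero. H\"older's inequality in $x$ then gives (i).

Since $q\ge4$, we have $W^{1,q}\subset C^{1/2}(\bar\Omega)$. By (i) and (\ref{basic}), the multiplication operator $U''\theta_z:W_0^{1,q}\to W^{-1,q}$ has $C^\tau$ norm $O(\eps)$ as a function of $z$. The operator $-\Delta$ is an isomorphism between these spaces, so (ii) follows by a Neumann series.

For (iii), write $\theta_zf_y=(\theta_zf)_y-\theta_z'f$. Then use (\ref{morrey}) and the bounds $\int|\theta_z|\,dy\le C\ell$, $|\theta_z|\le1/\nu$ and $|\theta_z'|\le C|\theta_z|/\nu$.
\end{proof}

Define the complex valued function
\[
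B(t,x,z)=-\big[\mathcal R_z(\theta_z\omega_{\ne}(t))\big](x,z).
\]
Its $x$-average is zero, because $\mathcal R_z$ commutes with horizontal translations. By interpolation,
\[
\|\omega_{\ne}(t,x,\cdot)\|_{C^\alpha}\le C\mu^{\frac1{1+\alpha}}\|\omega_{\ne}(t,x,\cdot)\|_{C^{1,\alpha}}^{\frac\alpha{1+\alpha}},
\]
and by (\ref{H2}) the last factor is bounded in $L_x^{1/\alpha}$. So Lemma \ref{lem-res}, with $\tau=\beta$ and with $\tau=\alpha$, yields
\begin{equation}\label{B}
\|B(t)\|_{C^\beta(\bar\Omega)}\le C\mu,\qquad\|B(t)\|_{C^\alpha(\bar\Omega)}\le C\mu^{\frac1{1+\alpha}}.
\end{equation}

Let $(X,Y)(t;x,y)$ be the trajectory of the particle that starts at $(x,y)$, with $X$ lifted to $\R$. Let $g=\omega-U'(y)$. The next lemma shows that $B$ describes the vertical displacement up to time $L$.

\begin{lemma}\label{lem-adi}
For $0\le t\le L$ we have $|g|\le C\mu$ and
\begin{equation}\label{disp}
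Y-y=B(t,X,y)-B(0,x,y)+O(\mu^{1+\kappa}).
\end{equation}
Moreover, for each $z\in[-1,1]$ there is a function $H_z(t,x)$ such that, for every particle and almost every $t\le L$,
\begin{equation}\label{adi}
|\partial_xH_z|\le C\mu^{1-\kappa},\qquad
\Big|\frac d{dt}\big(Y-H_z(t,X)\big)\Big|\le C\mu^{1-\kappa}(\nu+|y-z|).
\end{equation}
\end{lemma}

\begin{proof}
Let $[0,t_*]$ be the largest subinterval of $[0,L]$ on which $|Y-y|\le m$ for all particles. We first work on this interval. For $\eta$ between $y$ and $Y$, we have $|\omega(0,x,y)-U'(\eta)|\le2m$. In particular $|g|\le2m$. The function $\bar u-U$ has integral zero and derivative $\bar g$, so $|u-U|\le Cm$.

Step 1: A normal form for the flux $vg$. Define $R(t)$ by its action on test functions $\chi$:
\[
\int_\Omega R\chi=\int_\Omega\int_y^{Y}\big(\omega(0,x,y)-U'(\eta)\big)\,\chi(X,\eta)\,d\eta\,dx\,dy .
\]
(This is a variant of the finite amplitude pseudomomentum of \cite{KM}.) Define $S(t)$ by the same formula with the additional factor $u(t,X,Y)-U(\eta)$, which is $O(m)$. The flow preserves area and $|\eta-Y|\le m$, so $|\int R\chi|\le Cm^2\|\chi\|_{L^1}$, and similarly for $S$. Thus
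\[
\|R\|_{L^\infty}\le Cm^2,\qquad\|S\|_{L^\infty}\le Cm^3 .
\]
Differentiating the definition gives $\frac d{dt}\int R\chi=\int vg\chi+\int(UR+S)\chi_x$, that is,
\[
vg=(\partial_t+U\partial_x)R+S_x .
\]
The vorticity equation reads
\[
(\partial_t+U\partial_x)g+U''v+((u-U)g)_x+(vg)_y=0 .
\]
With $K=(u-U)g+U'R+S_y$, it becomes
\[
(\partial_t+U\partial_x)(g+R_y)+U''v+K_x=0 .
\]
We multiply by $\theta_z$, use $g_x=-\Delta v$, and remove the $x$-average. The result is
\begin{equation}\label{ray}
(-\Delta+U''\theta_z)v=-(\partial_t+c_z\partial_x)\big[\theta_z(\omega+R_y)_{\ne}\big]-\partial_x(\theta_zK+R_y).
\end{equation}

Step 2: The function $H_z$. Let $q=1/\beta$ and
\[
\Phi=-\mathcal R_z\big[\theta_z(\omega+R_y)_{\ne}\big],\qquad\Psi=\mathcal R_z(\theta_zK+R_y).
\]
By Lemma \ref{lem-res} and $\beta\le\kappa/16$,
\begin{gather*}
\|\Phi+\mathcal R_z(\theta_z\omega_{\ne})\|_{W^{1,q}}\le C\ell m^2/\nu\le C\mu^{1+\kappa},\qquad\|\Phi\|_{W^{1,q}}\le C\mu,\\
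\|\Psi\|_{W^{1,q}}\le C\ell(m^2+m^3/\nu)\le C\mu\nu .
\end{gather*}
Let $J$ be mollification in $x$ at scale $m$. The embedding $W^{1,q}\subset C^{1/2}$ gives
\[
\|J\phi-\phi\|_{L^\infty}\le Cm^{1/2}\|\phi\|_{W^{1,q}}.
\]
The inequality $\|f\|_{L^\infty}\le C\|f\|_{L^q}^{1-2/q}\|f\|_{W^{1,q}}^{2/q}$, applied to $f=\partial_xJ\phi$, gives
\[
\|\partial_xJ\phi\|_{L^\infty}\le Cm^{-2\beta}\|\phi\|_{W^{1,q}}\le C\mu^{-\kappa}\|\phi\|_{W^{1,q}}.
\]
Apply $J$ to (\ref{ray}). All terms, and hence also the time derivative, then lie in $L^\infty_tW^{-1,q}$ together with their $x$-derivatives. So we may apply $\mathcal R_z$, and
\[
Jv=(\partial_t+c_z\partial_x)J\Phi-\partial_xJ\Psi .
\]
Set $H_z(t,x)=(J\Phi)(t,x,z)$. This function is Lipschitz in $t$ and smooth in $x$. The bounds above and $|Jv-v|\le C\mu m$ give the first estimate in (\ref{adi}), and also
\begin{equation}\label{H}
\begin{split}
&H_z(t,x)=B(t,x,z)+O(\mu^{1+\kappa}),\\
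&(\partial_t+c_z\partial_x)H_z(t,x)=v(t,x,z)+O(\mu^{1-\kappa}\nu).
\end{split}
\end{equation}

Step 3: Conclusion. Along a trajectory,
\[
|\dot X-c_z|\le C(\nu+|y-z|),\qquad|\dot Y-v(t,X,z)|\le C\mu(\nu+|y-z|).
\]
With (\ref{H}), this proves the second estimate in (\ref{adi}). Take $z=y$ and integrate in time. Since $\mu^{1-\kappa}\nu L=\mu^{1+\kappa}$, we obtain (\ref{disp}). By (\ref{B}), it follows that $|Y-y|\le C\mu\le m/2$ on $[0,t_*]$. Hence $t_*=L$. Finally, $g(t,X,Y)=\omega(0,x,y)-U'(Y)=O(\mu)$.
\end{proof}

Now let
\[
h(x,y)=\omega_{\ne}(0,x,y)+U''(y)B(0,x,y).
\]
This plays the role of the integral transform that conjugates the linearized equation to free transport; compare \cite{BaM}. Conservation of vorticity gives $g(t,X,Y)+U'(Y)-U'(y)=\omega_{\ne}(0,x,y)$. Also $U'(Y)-U'(y)=U''(y)(Y-y)+O(\mu^{1+\alpha})$. By (\ref{disp}), therefore,
\begin{equation}\label{cons}
h(x,y)=g(t,X,Y)+U''(y)B(t,X,y)+O(\mu^{1+\kappa}),\qquad0\le t\le L .
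\end{equation}

We use the shear to bring particles from two vertical lines onto a common one. For $0<d\le T$, call $x$ \emph{$d$-good at time $t$} if
\[
\|\omega(t,x,\cdot)-1\|_{C^{1,\alpha}}\le d^{-1/2}.
\]
By (\ref{H2}) and Chebyshev's inequality, at each time every interval of length $d$ contains a $d$-good point.

\begin{lemma}\label{lem-two}
If $x_1,x_2$ are $d$-good at time $0$ and $|x_1-x_2|\le2d$, then
\[
|h(x_1,y)-h(x_2,y)|\le C\mu^{1+\kappa}\qquad\text{for all }y\in[-1,1].
\]
\end{lemma}

\begin{proof}
Let
\[
t_d=L\sqrt{d/T}\le L,\qquad\rho=\frac{8d}{t_d}=\frac{8\sqrt{dT}}L .
\]
Choose an interval $I=[z,z+\rho]\subset[-1,1]$ that contains $y$.

Step 1: Relative heights. Consider two particles that start at heights $y_1,y_2\in I$, at horizontal distance at most $2d$. At any time $t\le t_d$ at which $|X_1-X_2|\le20d$, (\ref{adi}) gives
\begin{equation}\label{rel}
|(Y_1-Y_2)-(y_1-y_2)|\le C\mu^{1-\kappa}\big(d+(\nu+\rho)t_d\big)\le C\mu^{3\kappa}\rho .
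\end{equation}
For the last inequality we used $8d=\rho t_d\le\rho L$ and $\nu t_d=\nu L^2\rho/(8T)\le C\rho L$, together with $\mu^{1-\kappa}L=\mu^{3\kappa}$.

Step 2: The meeting. For $i,j\in\{1,2\}$, let $\zeta(t)=X(t;x_i,z+\rho)-X(t;x_j,z)$. As long as $|\zeta|\le20d$ and $t\le t_d$, (\ref{basic}) and (\ref{rel}) give
\[
\dot\zeta=\big(1+O(\eps+\mu^{3\kappa})\big)\rho+O(\mu d)\in[\rho/2,\,2\rho].
\]
Since $|\zeta(0)|\le2d$ and $\rho t_d=8d$, it follows that $|\zeta|\le18d$ on $[0,t_d]$ and $\zeta(t_d)\ge2d$. Hence the interval
\[
\Big[\max_jX(t_d;x_j,z),\ \min_iX(t_d;x_i,z+\rho)\Big]
\]
contains a point $x_3$ that is $d$-good at time $t_d$. By the intermediate value theorem there are $y_1,y_2\in I$ with $X(t_d;x_i,y_i)=x_3$ for $i=1,2$. By (\ref{rel}), the heights $Y_i=Y(t_d;x_i,y_i)$ satisfy $|Y_1-Y_2|\le2\rho$.

Step 3: Comparison. Let $x$ be $d$-good at a time $t\le L$. Interpolating between $|g|\le C\mu$ and $\|g(t,x,\cdot)\|_{C^{1,\alpha}}\le Cd^{-1/2}$, we get
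\[
|g_y(t,x,\cdot)|\le C\mu^{\frac\alpha{1+\alpha}}d^{-1/2}.
\]
So over a vertical distance $2\rho$, the function $g(t,x,\cdot)$ varies by at most
\[
C\mu^{\frac\alpha{1+\alpha}+1-4\kappa}\le C\mu^{1+\kappa}.
\]
By (\ref{B}), on any vertical line the function $U''B(t)$ varies over $I$ by at most
\[
C\mu^{\frac1{1+\alpha}}\rho^\alpha\le C\mu^{1+\frac{\alpha^2}{1+\alpha}-4\alpha\kappa}\le C\mu^{1+\kappa}.
\]
Recall that $g(0)=\omega_{\ne}(0)$. These two bounds at $t=0$, followed by (\ref{cons}), give
\begin{align*}
h(x_i,y)&=h(x_i,y_i)+O(\mu^{1+\kappa})\\
&=g(t_d,x_3,Y_i)+U''(y_i)B(t_d,x_3,y_i)+O(\mu^{1+\kappa}).
\end{align*}
By the same bounds at $t=t_d$, the right sides for $i=1$ and $i=2$ differ by $O(\mu^{1+\kappa})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop2}]
Given $x$, let $d_n=2^{-n}T$, and choose $x_n\in[x,x+d_n]$ that is $d_n$-good at time $0$. Modulo $T$, the point $x_0$ can be chosen independently of $x$. Lemma \ref{lem-two} applies to the pair $x_n,x_{n+1}$ with $d=d_{n+1}$. After at most $C\ell$ steps we have $d_n^\alpha\le\mu^2$. Since $\|h\|_{C^\alpha}\le C$ by (\ref{H2}) and (\ref{B}), we obtain
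\[
|h(x,y)-h(x_0,y)|\le C\ell\mu^{1+\kappa}.
\]
The $x$-average of $h$ is zero, so $\|h\|_{L^\infty}\le C\ell\mu^{1+\kappa}$. As $\beta/\alpha=\kappa/4$, interpolation gives
\[
\|h\|_{C^\beta}\le C(\ell\mu^{1+\kappa})^{1-\kappa/4}\le C\mu^{1+\kappa/2}.
\]
By (\ref{basic}) and (\ref{B}),
\[
\|\omega_{\ne}(0)\|_{C^\beta}\le\|h\|_{C^\beta}+\|U''B(0)\|_{C^\beta}\le C(\mu^{\kappa/2}+\eps)\mu .
\]
For small $\eps$ this proves (\ref{goal}). Hence $\mu=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rig} for $p\ge2$]
Choose $0<\alpha\le\frac14$ with $\alpha<s-1-\frac1p$. Since $s-\frac2p>\frac12$, we have $W^{s,p}\subset C^\alpha(\bar\Omega)$. Also $W^{s,p}\subset L^p_xW^{s,p}_y\subset L^2_xC_y^{1,\alpha}$. So Proposition \ref{prop2} applies when $\eps_0$ is small.
\end{proof}

\end{document}
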